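\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}[lemma]{Remark}

\renewcommand\phi\varphi
\renewcommand\epsilon\varepsilon
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\ii{\mathrm i}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title[Non-reversible states for homogeneous dynamics on trees]{Non-reversible stationary states for homogeneous Ising and majority dynamics on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Glauber dynamics of the ferromagnetic Ising model on a regular tree, with constant couplings and a constant external field, has a non-reversible stationary measure if and only if the model has more than one Gibbs measure. In zero field, such a measure therefore exists at every positive temperature below the critical one. For the majority voter model on the undirected regular tree of odd degree, we prove that a non-reversible stationary measure exists if and only if the degree is at least five. This settles two questions of Lammers and Toninelli, whose examples required a preferred direction and, for the Ising model, unbounded couplings and a low temperature.
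\end{abstract}

\maketitle

\section{Introduction}

\subsection{Stationary and reversible states}
The reversible measures of the stochastic Ising model are its Gibbs measures. A classical problem asks whether there can be other stationary measures. On $\mathbb Z$ and $\mathbb Z^2$ there are none~\cite{HS}, and in higher dimension there are none that are translation invariant~\cite{Holley}.

The first example of a non-reversible stationary state is due to Lammers and Toninelli~\cite{LT}. They work on a regular tree at low temperature, and let the couplings grow at least quadratically from one generation to the next. Each spin then essentially follows its children and ignores its parent, and the thermal noise dies out along the generations. This allows a comparison with a majority voter model on the directed tree. They ask whether non-reversible stationary states also exist for the Ising model with \emph{constant} couplings at large inverse temperature, and for the majority voter model on the \emph{undirected} tree.

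\subsection{Dynamics without a preferred direction}
We answer both questions. For the Ising model we determine the exact range of parameters (Theorem~\ref{thm:ising}): on every regular tree of degree at least three, at every positive temperature and in every external field, \emph{a non-reversible stationary measure exists precisely when the Gibbs measure is not unique}.

For the majority voter model, which is the zero-temperature limit, the answer depends on the degree (Theorem~\ref{thm:voter}). Non-reversible stationary measures exist for all odd degrees from five on, but not in degree three.

\subsection{Sending a signal from infinity}
As in~\cite{LT}, we force the spins on a distant boundary to change in time, and show that the effect at the origin survives as the boundary recedes. The new difficulty is that information travels in both directions along each edge. Subtrees are no longer independent, and a signal produced by one of them may be spoilt by whatever is attached to it.

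For the Ising model we argue by contradiction. If all stationary measures were Gibbs, then a slowly driven system would be in local equilibrium far from its boundary. A finite piece of the tree would then act as a circuit computing the usual recursion for effective fields. When there is a phase transition, such a circuit can amplify. We feed it many delayed copies of a subtree whose root oscillates, and obtain a deeper subtree whose root oscillates with the same period and with the same lower bound on the amplitude. Iterating gives a time-periodic solution in infinite volume, and its time average cannot be reversible.

Two observations control the feedback. First, a subtree can be connected to the rest of the circuit through any one of a large number of branches, and by monotonicity at least one of these has little influence on its root. Second, symmetry forces distant copies to be almost uncorrelated, however long the dynamics runs. No quantitative mixing estimate is needed, which is why the argument covers the whole coexistence region.

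For the majority voter model the construction is explicit. The negative result in degree three comes from a maximum principle for the flow of energy.

\subsection{Further questions}
The proof of Theorem~\ref{thm:ising} is indirect and does not describe the non-reversible measure. In particular, the periodic solution is built under a hypothesis that turns out to be false, so we do not prove that time-periodic solutions exist. We also do not know whether the measures in our theorems can be chosen invariant under all automorphisms that fix an end of the tree. Zero-temperature dynamics in even degree, where ties occur, is not treated here, and our methods say nothing about Euclidean lattices.

\subsection{Related literature}
Shriver~\cite{Shriver} extended Holley's theorem to a class of non-amenable groups. It follows from his work that a stationary measure of the Ising dynamics which is invariant under all automorphisms of the tree is Gibbs, so the measures of Theorem~\ref{thm:ising} necessarily break this symmetry. Mixing times on finite trees are studied in~\cite{BKMP,MSW}, and convergence to the plus phase from biased initial states in~\cite{CM}. The majority voter model in degree three with i.i.d.\ initial opinions is analysed in~\cite{Howard,DS}. The recent preprint~\cite{Active} concerns a non-reciprocal majority automaton on trees, in which the parent receives extra weight.

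We use the standard recursion for Gibbs measures on trees~\cite[Chapter~12]{Georgii}. Sharpening a threshold by composing a gate with itself, and the type of inequality in~\eqref{eq:MS}, go back to Moore and Shannon~\cite{MS}. Lemma~\ref{lem:cov} is a variant of the correlation bounds for factors of i.i.d.\ in~\cite{BSV,BGHV}. We give a short proof of the form that we need.

\section{Definitions and main results}

\begin{definition*}[Regular trees and branches]
For $d\geq2$, let $\mathcal T^d$ be the undirected tree in which every vertex has degree $d+1$, and let $\mathbb V$ be its vertex set. Deleting an edge leaves two components, called \emph{opposite branches}, each rooted at an endpoint of that edge. In a branch, each vertex $x$ has $d$ children and a parent $p(x)$, the parent of the root being the root of the opposite branch. The \emph{depth} of $x$ is its distance to the root. We fix one branch and call its root $o$.
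\end{definition*}

\begin{definition*}[Poisson clocks]
The \emph{clock} of a vertex is a Poisson process of rate one on $\mathbb R$, whose points carry independent marks that are uniform in $[0,1]$. Under $\P$, the clocks of different vertices are independent.
\end{definition*}

Both models are Feller processes on $\{+,-\}^{\mathbb V}$, where we identify $\pm$ with $\pm1$. We write $\sigma(t)$ for the configuration at time $t$ and $L$ for the generator. Local functions form a core for $L$, and a probability measure $\mu$ is stationary if and only if $\mu(Lf)=0$ for all local $f$; see~\cite[Chapter~I]{Liggett}.

\subsection{The majority voter model}
Let the degree $d+1$ be odd. When the clock at $x$ rings, $x$ adopts the opinion of the majority of its $d+1$ neighbours. Thus $x$ flips at rate $c_x(\sigma)$, the indicator that it disagrees with this majority. Call $\mu$ \emph{frozen} if $\mu(c_x)=0$ for all $x$. The reverse of an allowed flip is never allowed, so by detailed balance a measure is reversible if and only if it is frozen.

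\begin{theorem}[The undirected majority voter model]\label{thm:voter}
On the regular tree of degree three, every stationary measure of the majority voter model is frozen. On every regular tree of odd degree at least five, there is a stationary measure which is not frozen, and hence not reversible.
\end{theorem}

\subsection{The Ising Glauber dynamics}
Fix $\beta\in[0,\infty)$ and $B\in\mathbb R$. For a finite set $A\subset\mathbb V$ and a configuration $\sigma$, define the probability measure
\[
\nu_{A,\sigma}(\eta)\propto\exp\Big(\beta\sum_{xy}\eta_x\eta_y+B\sum_{x\in A}\eta_x\Big)\,1_{\{\eta=\sigma\text{ outside }A\}},
\]
where the first sum runs over the edges that meet $A$. Gibbs measures are the probability measures invariant under all these kernels. In the Glauber dynamics, a ring at $x$ sets the spin at $x$ to $+$ if its mark is less than $\frac12+\frac12\tanh(B+\beta\sum_{y\sim x}\sigma_y)$, and to $-$ otherwise. This rule preserves the coordinatewise order. A measure is reversible if and only if it is Gibbs~\cite[Section~IV.2]{Liggett}.

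Put
\[
\theta=\tanh\beta,\qquad g(h)=\artanh(\theta\tanh h),\qquad F(h)=B+d\,g(h).
\]
The Gibbs measure is non-unique if and only if $F$ has more than one fixed point. This happens exactly when $d\theta>1$ and $|B|\leq B_c$, for an explicit $B_c=B_c(\beta,d)>0$; see~\cite[Section~12.2]{Georgii}.

\begin{theorem}[The homogeneous Ising model]\label{thm:ising}
Let $d\geq2$, $\beta\in[0,\infty)$ and $B\in\mathbb R$. The Glauber dynamics on $\mathcal T^d$ has a non-reversible stationary measure if and only if the Gibbs measure is not unique. In particular, for $B=0$ it has one if and only if $d\tanh\beta>1$.
\end{theorem}

\begin{remark}
The boundary $|B|=B_c$ of the coexistence region is included. Note also that in degree three and zero field, non-reversible stationary states exist for every finite $\beta>\artanh\frac12$, but not for $\beta=\infty$.
\end{remark}

\section{The majority voter model}

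This section proves Theorem~\ref{thm:voter}. It is independent of Section~\ref{sec:ising}.

\subsection{Degree three}
For a stationary measure $\mu$ and neighbours $x,y$, put
\[
Q_\mu(x,y)=\mu(c_x\sigma_x\sigma_y).
\]
This is the net rate at which flips of $x$ create a disagreement on the edge $xy$. Since $L(\sigma_x\sigma_y)=-2(c_x+c_y)\sigma_x\sigma_y$, we have $Q_\mu(x,y)=-Q_\mu(y,x)$.

\begin{proof}[Proof of Theorem~\ref{thm:voter} in degree three]
Let $Q^*$ be the maximum of $Q_\mu(x,y)$ over the compact set of stationary measures. By symmetry it does not depend on $(x,y)$, and so $Q^*\geq0$. If $Q^*=0$, then every $Q_\mu$ vanishes by antisymmetry. Since $\sum_{y\sim x}Q_\mu(x,y)\leq-\mu(c_x)$, every stationary measure is then frozen.

Suppose that $Q^*>0$, and choose $\mu$ with $Q_\mu(o,p(o))=Q^*$. If $x$ has children $y$ and $z$, then
\begin{align*}
Q_\mu(y,x)+Q_\mu(z,x)&=2\mu(\sigma_y=\sigma_z\neq\sigma_x)\geq2\mu(c_x=1,\ \sigma_x=\sigma_{p(x)})\\
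&=2Q_\mu(x,p(x))+2\mu(c_x=1,\ \sigma_x\neq\sigma_{p(x)}).
\end{align*}
Both terms on the left are at most $Q^*$. By induction on the depth, every $x$ in the branch of $o$ therefore satisfies $Q_\mu(x,p(x))=Q^*$ and
\begin{equation}\label{eq:nobackflow}
\mu(c_x=1,\ \sigma_x\neq\sigma_{p(x)})=0.
\end{equation}

Run the stationary process. By~\eqref{eq:nobackflow}, almost surely no vertex of the branch ever flips while it disagrees with its parent. The branch thus follows an autonomous rule: at a ring, a vertex copies its children if they agree, and otherwise does nothing. Its evolution is therefore almost surely a function of the initial state and of its own clocks, and is independent of the clock at $p(o)$.

The root flips at rate $\mu(c_o)\geq Q^*$, so it flips at least twice during $[0,2/Q^*]$ with positive probability. With positive probability, the clock at $p(o)$ is moreover silent in this interval. At one of the two flips, $o$ then disagrees with its parent, a contradiction.
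\end{proof}

\subsection{Degree five and higher}
Let $d\geq4$ be even. Call $o$ \emph{active}, and recursively declare four children of each active vertex to be active. Among the other $d-4$ children, half start with their entire branch equal to $+$, and half with their entire branch equal to $-$. These branches never change, and their votes cancel. An active vertex therefore follows the majority of its parent and its four active children.

Fix a large constant $G\geq4000$ and put $G_k=(11/10)^{\lfloor k/2\rfloor}G$. We give each active vertex at depth $k$ a \emph{schedule}. This is a bi-infinite sequence of \emph{switches} $J$ with alternating signs, at deterministic times $\tau(J)$ which are at least $G_k$ apart. The root has its switches at the times $iG$, $i\in\mathbb Z$. Suppose that $x$ has depth $k$ and switches at the times $(\tau_i)_{i\in\mathbb Z}$.
\begin{itemize}
\item If $k$ is even, its four active children copy its schedule. The four copies of a switch are called its \emph{triggers}.
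\item If $k$ is odd, label the active children $y_i$, with $i$ read modulo $4$. The $i$th switch of $x$ gives rise to two switches of the same sign: one of $y_i$ at time $\tau_i-G_k/10$, and one of $y_{i-1}$ at time $\tau_i$. The latter is its only trigger.
\end{itemize}
In the second case, $y_i$ has consecutive switches at $\tau_i-G_k/10$, $\tau_{i+1}$ and $\tau_{i+4}-G_k/10$. Their signs alternate, and they are at least $G_{k+1}$ apart, as required.

Now fix $n\geq1$ and define the \emph{arrival time} $A(J)$ of each switch at depth $k\leq n$. For $k=n$, set $A(J)=\tau(J)$. For $k<n$, let $A(J)$ be the first ring of the clock at its vertex after three of its four triggers have arrived ($k$ even), or after its trigger has arrived ($k$ odd). The law of $D_k=A(J)-\tau(J)$ depends only on $k$ and $n$. Let $a_k$ be its median.

\begin{lemma}\label{lem:tight}
We have $\P(|D_k-a_k|>s)\leq2e^{-s/6}$ for $s\geq0$ and $k\leq n$, and $|a_k-a_{k+1}|\leq36$ for $k<n$.
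\end{lemma}

\begin{proof}
Say that an absolutely continuous distribution function $H$ has \emph{width at most $W$} if $H(1-H)\leq WH'$ almost everywhere. Adding an independent standard exponential variable $\xi$ increases the width by at most one. Indeed, $\tilde H(t)=\E H(t-\xi)$ satisfies $\tilde H'(t)=\E H'(t-\xi)=H(t)-\tilde H(t)$, and so
\begin{align*}
\tilde H(t)(1-\tilde H(t))&=\E[H(t-\xi)(1-H(t-\xi))]+\Var H(t-\xi)\\
&\leq W\tilde H'(t)+\E[(H(t)-H(t-\xi))^2]\leq(W+1)\tilde H'(t).
\end{align*}
The third smallest of four independent copies has distribution function $f(H)$, where $f(u)=4u^3-3u^4$. Its width is at most $2W/3$, because on $[0,1]$ we have
\begin{equation}\label{eq:MS}
f(u)(1-f(u))=\frac{(4-3u)(1+2u+3u^2)}{12}\,f'(u)u(1-u)\leq\frac23f'(u)u(1-u).
\end{equation}
Here we used that $8-(4-3u)(1+2u+3u^2)=9u(u-\frac23)^2+(6u^2-9u+4)>0$.

The triggers of a switch depend on disjoint sets of clocks, and $D_{n-1}$ is exponential, with width at most one. By downward induction, for $k<n$ the width of $D_k$ is at most $5$ if $k$ is even and at most $6$ if $k$ is odd. Hence $\log(H/(1-H))$ has derivative at least $1/6$ wherever it is finite, which gives the tail bound. Finally, $D_k$ is an exponential variable plus one of at most four copies of $D_{k+1}$. Thus $\P(|D_k-a_{k+1}|>36)\leq8e^{-3}+e^{-18}<\frac12$, which gives the second claim.
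\end{proof}

A \emph{phase} is a pair $(J,J')$ of consecutive switches of one vertex. Its sign is the sign of $J$. A phase at depth $k<n$ has \emph{supports}, which are phases of the same sign belonging to distinct children. For even $k$, these are its four copies. For odd $k$, the supports of the phase $[\tau_i,\tau_{i+1}]$ are the three phases
\begin{equation}\label{eq:supports}
[\tau_{i-2},\,\tau_{i+1}-\tfrac{G_k}{10}],\qquad[\tau_i-\tfrac{G_k}{10},\,\tau_{i+1}],\qquad[\tau_i,\,\tau_{i+3}-\tfrac{G_k}{10}]
\end{equation}
of $y_{i+1}$, $y_i$ and $y_{i-1}$ respectively. Call a phase \emph{punctual} if both its switches satisfy $|A-\tau-a_k|\leq G_k/100$ and all its supports are punctual. By Lemma~\ref{lem:tight}, we can fix $G$, independently of $n$, so that each phase of the root fails to be punctual with probability at most
\begin{equation}\label{eq:union}
\sum_{k\geq0}4^{k+1}e^{-G_k/600}\leq\frac13.
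\end{equation}

From now on we consider only the phases $[iG,(i+1)G]$ of the root with $0\leq i\leq n$, and their iterated supports. These are finite in number. Start the dynamics at a deterministic time which precedes $\tau(J)+a_k-G_k$ for all their switches. Force the active vertices at depth $n$ to follow their schedules exactly. Initial opinions that have not been specified are arbitrary.

\begin{lemma}\label{lem:phase}
Let $(J,J')$ be a punctual phase of sign $s$ of a vertex $x$ at depth $k$, and let
\[
\zeta=\inf\{t\geq\tau(J')+a_k-G_k/5:\sigma_{p(x)}(t)=-s\}.
\]
Then $\sigma_x(t)=s$ whenever $A(J)\leq t<\min\{A(J'),\zeta\}$.
\end{lemma}

\begin{proof}
This is clear for $k=n$, and we use downward induction. Take $s=+$, and choose the origin and unit of time so that $a_k=0$ and $G_k=1$. Then $|a_{k+1}|\leq0.009$, and $|A-\tau|\leq0.02$ for the switches of the phase and of its supports. Write $(J_y,J_y')$ for the support belonging to a child $y$, and $\zeta_y$ for the corresponding time. Put $u=\tau(J')-0.2$. Since $\tau(J_y)\leq\tau(J)\leq\tau(J')-1$ and $\tau(J'_y)\geq\tau(J')-0.1$, every support satisfies
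\begin{equation}\label{eq:order}
\max\{A(J),A(J_y)\}<u<A(J_y')\qquad\text{and}\qquad A(J)<\zeta_y.
\end{equation}
At least three supports also satisfy $A(J_y)<A(J)$. For even $k$ this is the definition of $A(J)$. For odd $k$ it holds for the trigger by definition, and for the other two supports because $\tau(J_y)\leq\tau(J)-0.1$. By induction these three children are $+$ at the ring $A(J)$, so $\sigma_x(A(J))=+$.

Let $v$ be the next time at which $x$ flips, and suppose that $v<\min\{A(J'),\zeta\}$. By~\eqref{eq:order} we have $\zeta_y\geq v$ for every support. So $y$ is $+$ just before $v$ whenever $A(J_y)<v\leq A(J'_y)$. If $v\leq u$, this applies to three children, and $x$ cannot flip. Hence $u<v<\zeta$, and the parent of $x$ is $+$. At least three active children must then be $-$, and each of those that carries a support has $A(J'_y)<v$.

If $k$ is even, three triggers of $J'$ have therefore arrived before $v$. If $k$ is odd, two of the supports in~\eqref{eq:supports} have $A(J'_y)<v$. The last support is not one of them, since it has $A(J_y')>A(J')$. So the middle one is, and it ends with the trigger of $J'$. In both cases $A(J')\leq v$, because $v$ is a ring at $x$. This is a contradiction.
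\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:voter} in degree at least five]
Put $t_i=a_0+(i+\frac12)G$. By Lemma~\ref{lem:phase} and~\eqref{eq:union}, $\sigma_o(t_i)$ equals the sign of the $i$th phase with probability at least $2/3$. The root therefore flips at least $n/3$ times during $[t_0,t_n]$ in expectation. Let $\mu_n$ be the average of the law of $\sigma(t)$ over this interval. Then $\mu_n(c_o)\geq1/(3G)$. Moreover, $|\mu_n(Lf)|\leq2\|f\|_\infty/(nG)$ for each local $f$ that does not depend on the forced vertices. Any subsequential limit of $(\mu_n)$ is thus stationary and not frozen.
\end{proof}

\section{The Ising model}\label{sec:ising}

By monotonicity, every stationary measure lies stochastically between the minus and plus Gibbs measures~\cite[Sections~IV.2--3]{Liggett}. If the Gibbs measure is unique, it is therefore the only stationary measure. For the rest of this section we assume that it is not unique. The extreme fixed points $h^\pm=\lim_{r\to\infty}F^r(\pm\infty)$ of $F$ then satisfy $h^-<h^+$.

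\subsection{Circuits}
A \emph{circuit} is a finite subtree of a branch which contains the root, and in which each vertex has either all of its children (an \emph{interior} vertex) or none (a \emph{leaf}). Each leaf is either an \emph{input}, or a \emph{constant} with a fixed value in $[h^-,h^+]$. Given values at the inputs, we compute values at the interior vertices by
\[
h_x=B+\sum_{y:\,p(y)=x}g(h_y).
\]
The \emph{output} is the value at the root. As $0<g'\leq\theta<1$, the output is strictly increasing and $\theta^k$-Lipschitz in the value of a leaf at depth $k$.

A spin $\pm$ placed at an input counts as the value $\pm\infty$, where $g(\pm\infty)=\pm\beta$. For a finite connected set $A\ni o$, write $\Gamma_A(\sigma)$ for the mean of the spin at $o$ under $\nu_{A,\sigma}$. Summing out the spins from the boundary inwards gives
\begin{equation}\label{eq:DLR}
\Gamma_A(\sigma)=\tanh(h+g(h')).
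\end{equation}
Here $h$ and $h'$ are the outputs of the circuits in the branch of $o$ and in the opposite branch whose interior vertices make up $A$, with the spins of $\sigma$ at their leaves.

A circuit is \emph{pure} if all its constants equal $h^-$ or $h^+$. Every $c\in[h^-,h^+]$ can be approximated by the output of a pure circuit without inputs. To see this, take the full tree of depth $k$ and change its leaves from $h^-$ to $h^+$ one at a time. The output moves from $h^-$ to $h^+$ in steps of at most $\theta^k(h^+-h^-)$.

\begin{lemma}\label{lem:unstable}
There are a circuit $\Phi$ and a point $h^0\in(h^-,h^+)$ such that $\phi(h):=\Phi(h,\dots,h)$ satisfies $\phi(h^0)=h^0$ and $\lambda:=\phi'(h^0)>1$.
\end{lemma}

\begin{proof}
The derivative $F'(h)$ is strictly decreasing in $|h|$. If $F$ has a fixed point $h^0\in(h^-,h^+)$, then by Rolle's theorem $F'$ takes the value $1$ on both sides of $h^0$. Hence $F'(h^0)>1$, and a single vertex with $d$ inputs will do.

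Otherwise we may assume, after reversing all signs if necessary, that $F(h)>h$ on $(h^-,h^+)$. The same holds for $h<h^-$, so $F'(h^-)=1$. Take the full tree of depth $k$ in which one leaf has the value $c$ and all others are inputs. Let $\phi_c(h)$ be its output when all inputs equal $h$. Fix $v\in(h^-,h^+)$. Since $F^k(v)\to h^+$, we can choose $k$ such that
\[
\phi_{h^-}(v)\geq F^k(v)-\theta^k(h^+-h^-)>v.
\]
On the other hand, $\phi_{h^-}(h^-)=h^-$ and $\phi_{h^-}'(h^-)=1-d^{-k}<1$. So $\phi_{h^-}$ has a fixed point $h_1\in(h^-,v)$ with $\phi_{h^-}(h)<h$ on $(h^-,h_1)$.

Since $\partial_c\phi_c>0$, the equation $\phi_{c(h)}(h)=h$ defines a smooth function $c(h)$ near $h_1$. It satisfies $c(h_1)=h^-$, and $c(h)\in(h^-,h^+)$ for $h$ slightly below $h_1$. By the mean value theorem, one such point $h^0$ has $c'(h^0)<0$. For $c=c(h^0)$ we get $\phi_c'(h^0)=1-c'(h^0)\,\partial_c\phi_c(h^0)>1$.
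\end{proof}

Fix $\rho>0$ such that $[h^0-\rho,h^0+\rho]\subset(h^-,h^+)$, and such that $\phi(h)-h$ has the sign of $h-h^0$ on this interval. The next lemma provides the amplifier. It will be essential that $M$ does not depend on $a_\pm$ or on $k$.

\begin{lemma}\label{lem:threshold}
For every $\delta\in(0,1)$ there is an integer $M$ with the following property. Let $a_-<a_+$ be real numbers, $\alpha\in[-1,1]$, and $k\geq1$ an integer. Then there is a pure circuit whose inputs are divided into $M$ groups and carry weights $w_i\in(0,1/k]$, summing to one in each group, such that:
\begin{enumerate}
\item Distinct inputs are at distance at least $2k$.
\item Suppose that input $i$ has the value $a_{s_i}$, where $s_i\in\{+,-\}$. If $\sum_{i\in I}w_is_i\geq\alpha+\delta$ for every group $I$, then the output exceeds $h^0+\rho$. If $\sum_{i\in I}w_is_i\leq\alpha-\delta$ for every group $I$, then the output is less than $h^0-\rho$.
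\end{enumerate}
\end{lemma}

\begin{proof}
The circuit attenuates its inputs, averages them, and then amplifies the averages. Write the partial derivatives of $\Phi$ at $(h^0,\dots,h^0)$ as $\lambda q_i$, so that $0<q_i\leq\theta$ and $\sum q_i=1$. The second derivatives of $\Phi$ are bounded, so for some $C_0>0$,
\[
\Big|\Phi\big((h^0+u_i)_i\big)-h^0-\lambda\sum q_iu_i\Big|\leq C_0\max u_i^2.
\]
Let $\Phi^N$ be the circuit obtained by attaching a copy of $\Phi^{N-1}$ to each input of $\Phi$, where $\Phi^0$ is a single input. Give each input of $\Phi^N$ the product $w_i\leq\theta^N$ of the corresponding $N$ numbers $q$. Put $C=4C_0/(\lambda-1)$. If $\max|u_i|\leq\kappa\leq1/C$, then
\begin{equation}\label{eq:linear}
\Big|\Phi^N\big((h^0+\lambda^{-N}u_i)_i\big)-h^0-\sum w_iu_i\Big|\leq C\kappa^2\qquad\text{for all }N.
\end{equation}
Indeed, by induction we may apply~\eqref{eq:linear} with $\kappa/\lambda$ to the copies of $\Phi^{N-1}$. Their outputs are within $2\kappa/\lambda$ of $h^0$, so the total error is at most $C\kappa^2/\lambda+4C_0\kappa^2/\lambda^2\leq C\kappa^2$.

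Set $\kappa=\delta/(4\lambda C)$ and $\kappa'=\kappa\delta/(4\lambda)$. By the choice of $\rho$, there is an $N'\geq1$ with
\[
\phi^{N'}(h^0+\kappa')>h^0+\rho,\qquad\phi^{N'}(h^0-\kappa')<h^0-\rho.
\]
Let $M$ be the number of inputs of $\Phi^{N'}$.

Now let $a_\pm$, $\alpha$ and $k$ be given, and put $\psi_c(h)=B+g(h)+(d-1)g(c)$. The iterate $\psi_c^{k'}$ is computed by a circuit with a single input at depth $k'$, all other leaves being constants of value $c$. For $c=h^\pm$, the map $\psi_c$ is a contraction with fixed point $h^\pm$. For all large $k'\geq k$, the intermediate value theorem therefore gives $c\in[h^-,h^+]$ with
\[
\tfrac{1-\alpha}2\psi_c^{k'}(a_-)+\tfrac{1+\alpha}2\psi_c^{k'}(a_+)=h^0.
\]
This means that $\psi_c^{k'}(a_s)=h^0+\eta(s-\alpha)$ for $s=\pm$, where $0<\eta\leq\theta^{k'}(a_+-a_-)$. Define $N$ by $\kappa/\lambda<2\eta\lambda^N\leq\kappa$, taking $k'$ so large that $\theta^N\leq1/k$.

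Attach a copy of $\Phi^N$ to each input of $\Phi^{N'}$, and a copy of the circuit $\psi_c^{k'}$ to each input of these copies. The $M$ copies of $\Phi^N$ define the groups and the weights, and (1) is clear. If $\sum_{i\in I}w_is_i\geq\alpha+\delta$, apply~\eqref{eq:linear} with $u_i=\eta\lambda^N(s_i-\alpha)$. It shows that the corresponding copy of $\Phi^N$ has output at least
\[
h^0+\kappa\delta/(2\lambda)-C\kappa^2=h^0+\kappa'.
\]
This gives the first half of (2), and the second half is symmetric. Finally, (2) consists of finitely many strict inequalities. They persist when each constant is replaced by a pure circuit that approximates it well enough.
\end{proof}

\subsection{Periodically driven systems}
Let $T>0$ and $\omega=2\pi/T$. For a $T$-periodic function $u$, write
\[
\langle u\rangle=\frac1T\int_0^Tu(t)\,dt,\qquad\hat u=\langle e^{-\ii\omega t}u\rangle.
\]
A \emph{driven system} consists of a finite connected set of \emph{free} vertices, together with a deterministic $T$-periodic $\pm$-valued step function at each vertex of its outer boundary. The free spins follow the Glauber dynamics, the boundary spins follow their step functions, and all other spins are set to $+$.

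Almost surely, there are arbitrarily early unit intervals in which every free vertex rings and all marks are small enough to force a $+$. Coupling from the past~\cite{PW} therefore defines $(\sigma(t))_{t\in\mathbb R}$ as a function of the clocks at the free vertices. The law $\mu_t$ of $\sigma(t)$ is $T$-periodic, and
\begin{equation}\label{eq:forward}
\tfrac{d}{dt}\mu_t(f)=\mu_t(Lf)\quad\text{for almost every }t
\end{equation}
whenever $f$ depends only on free spins. All driven systems are built from the same clocks. By monotonicity, freezing some free vertices at $+$ increases the remaining free spins, and freezing them at $-$ decreases these spins.

A \emph{source of depth $n$} is the part of a driven system that lies in one branch, subject to the condition that all vertices of depth at most $n$ are free. Deeper vertices may be free as well. A source can be copied to any other branch and delayed in time, and two sources in opposite branches form a driven system. Let $S_n^\pm$ be the source in which exactly the vertices of depth at most $n$ are free, with boundary constantly $\pm$. To \emph{realise a pure circuit at level $n$} is to make its interior vertices free and to replace each constant $h^\pm$ by a copy of $S_n^\pm$.

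The next lemma says that $S_n^\pm$ does act as the constant $h^\pm$. For the root $z$ of a branch, let $H_z^r(\sigma)$ be the output of the full tree of depth $r$ in this branch, with the spins of $\sigma$ at its leaves.

\begin{lemma}\label{lem:constants}
There is a sequence $\epsilon_r\to0$ such that, in any driven system in which the branch rooted at $z$ carries $S_n^\pm$ with $n\geq r\geq1$, we have $\E|H_z^r(\sigma(t))-h^\pm|\leq\epsilon_r$ for all $t$.
\end{lemma}

\begin{proof}
Consider $S_n^+$; the other case is symmetric. We have $H_z^r\leq F^r(\infty)$ and $F^r(\infty)\downarrow h^+$, so it suffices to bound $\E[F^r(\infty)-H_z^r]$. This quantity only increases if we freeze $p(z)$ at $-$. The branch then has a finite-volume Ising law, under which
\[
\E\tanh(H_z^r-\beta)=\E\sigma_z=\tanh(F^{n+1}(\infty)-\beta)\geq\tanh(h^+-\beta).
\]
All arguments of $\tanh$ here lie in a fixed compact interval. It follows that $\E[F^r(\infty)-H_z^r]$ is at most a constant times $F^r(\infty)-h^+$.
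\end{proof}

\begin{lemma}\label{lem:cov}
Let $\mathcal D$ and $\mathcal D'$ be disjoint branches whose roots are at distance at least $2k$. Let $f$ and $f'$ be $[-1,1]$-valued functions of finitely many clocks. Suppose that $f$ is invariant under all automorphisms of the tree that fix $\mathcal D$ pointwise, and $f'$ under all those that fix $\mathcal D'$ pointwise. Then $|\Cov(f,f')|\leq2d^{-(k-1)/2}$.
\end{lemma}

\begin{proof}
Let $f=\sum_Sf_S$ be the orthogonal (Hoeffding) decomposition of $f$ with respect to the independent clocks, indexed by finite sets $S\subset\mathbb V$. Put $q(x)=\sum_{S\ni x}\|f_S\|_2^2/|S|$, and define $q'$ in the same way from $f'$. These are measures on $\mathbb V$ of mass at most one, with the same invariance as $f$ and $f'$ respectively. By the Cauchy--Schwarz inequality,
\[
|\Cov(f,f')|\leq\sum_x\sum_{S\ni x}\frac{\|f_S\|_2\|f'_S\|_2}{|S|}\leq\sum_x\sqrt{q(x)q'(x)}.
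\]
Delete a middle edge of the path between the two roots. This leaves branches $U\supset\mathcal D$ and $U'\supset\mathcal D'$. The branch $U'$ has at least $d^{k-1}$ disjoint images under the automorphisms fixing $\mathcal D$, so $q(U')\leq d^{1-k}$. Likewise $q'(U)\leq d^{1-k}$. Splitting the last sum between $U'$ and $U$ bounds it by $\sqrt{q(U')}+\sqrt{q'(U)}$.
\end{proof}

\subsection{Two consequences of reversibility}
We shall derive a contradiction from the hypothesis
\begin{equation}\tag{H}\label{H}
\text{every stationary measure is reversible, that is, Gibbs.}
\end{equation}
Say that a driven system has \emph{radius $n$} if all vertices within distance $n$ of $o$ are free. Write $m(t)=\E\sigma_o(t)$ and $m^A(t)=\E\Gamma_A(\sigma(t))$.

\begin{lemma}\label{lem:slow}
Assume~\eqref{H}. For every finite connected $A\ni o$ and every $\epsilon>0$, there is an $n_0$ such that $|\hat m-\hat m^A|\leq\epsilon$ for all driven systems of radius $n_0$ and period $T\geq n_0$.
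\end{lemma}

\begin{proof}
The local function $f=\sigma_o-\Gamma_A$ has mean zero under every Gibbs measure. If the lemma fails, then there is a sequence of systems, with radius and period tending to infinity, and of angles $\vartheta$, such that $\langle\cos(\omega t+\vartheta)\mu_t(f)\rangle>\epsilon$. The probability measures $\pi^\pm=\langle(1\pm\cos(\omega t+\vartheta))\mu_t\rangle$ then satisfy $\pi^+(f)-\pi^-(f)>2\epsilon$.

For any local $u$, integration by parts in~\eqref{eq:forward} gives $|\pi^\pm(Lu)|\leq\omega\|u\|_\infty$ once the radius is large. Since $\omega\to0$, all subsequential limits of $\pi^\pm$ are stationary. By~\eqref{H} they are Gibbs, so $\pi^\pm(f)\to0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:noperiodic}
Assume~\eqref{H} and fix $T$. Along any sequence of driven systems of period $T$ whose radius tends to infinity, we have $\hat m\to0$.
\end{lemma}

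\begin{proof}
Along a subsequence, $\langle\mu_t\rangle$ converges weakly to a probability measure $\mu$, and $\langle e^{-\ii\omega t}\mu_t\rangle$ to a complex measure $\pi$. It suffices to show that any such $\pi$ vanishes. We have $|\pi(f)|\leq\mu(|f|)$ for continuous $f$, so $\pi=\psi\mu$ with $|\psi|\leq1$. By~\eqref{eq:forward}, local functions satisfy $\mu(Lf)=0$ and $\pi(Lf)=\ii\omega\pi(f)$. Since they form a core, $\mu$ is stationary and the semigroup $(P_s)$ satisfies $\pi P_s=e^{\ii\omega s}\pi$.

By~\eqref{H}, $P_s$ is self-adjoint on $L^2(\mu)$, and hence $P_s\psi=e^{\ii\omega s}\psi$. For $s=T/4$ the number $e^{\ii\omega s}$ is not real, so $\psi=0$.
\end{proof}

\subsection{Propagating an oscillation}
We now show that~\eqref{H} also implies the opposite of Lemma~\ref{lem:noperiodic}. The order in which the constants are chosen matters. First put
\[
\gamma=\min_{|b|\leq\beta}\big(\tanh(h^0+\rho+b)-\tanh(h^0-\rho+b)\big)\in(0,2),\qquad\epsilon=\frac\gamma{64},\qquad\delta=\frac{\gamma\epsilon}{36}.
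\]
Let $M$ be given by Lemma~\ref{lem:threshold}. Then choose $K=d^\ell$ with $\ell\geq1$, and $k\geq1$, so large that
\begin{equation}\label{eq:Delta}
\Delta:=\frac2K+\Big(\frac1k+2d^{-(k-1)/2}\Big)^{1/2}+\frac1{\sqrt k}\leq\frac{\epsilon\delta}{3M}.
\end{equation}

Number the leaves of the full tree of depth $\ell$ as $z_1,\dots,z_K$. For $0\leq j\leq K$, let the \emph{environment} $E_j$ be the pure circuit on this tree with the constant $h^+$ at $z_1,\dots,z_j$ and $h^-$ at the other leaves. For a source $X$ with root $y$, let $[X,E_j]_n$ be the driven system formed by $X$ and, in the opposite branch, the realisation of $E_j$ at level $n$. Write $m_j(t)=\E\sigma_y(t)$ in this system. We call $X$ \emph{$n$-good} if it has depth $n$ and
\[
|\hat m_j|\geq\gamma/4\qquad\text{for all }0\leq j\leq K.
\]

\begin{proposition}\label{prop:step}
Assume~\eqref{H}. There is an $n_0$ such that the following holds for all $T\geq n_0$ and $n\geq n_0$. If there is an $n$-good source of period $T$, then there is an $(n+1)$-good source of period $T$.
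\end{proposition}

\begin{proof}
\emph{Step 1: a finite family of circuits.}
Let $1\leq j\leq K$, and consider $E_j$ together with the vertex $y$ adjacent to its root. Delete the leaf $z_j$, and root the remaining tree at the former neighbour of $z_j$. This gives a pure circuit $R_j$ with the single input $y$. It has the constant $h^+$ at $z_i$ for $i<j$, and $h^-$ for $i>j$. Let $a_-^j<a_+^j$ be its outputs when a spin $-$ or $+$ is placed at $y$.

For $\alpha\in\delta\mathbb Z\cap[-1,1]$, take the circuit of Lemma~\ref{lem:threshold} for $a^j_\pm$, $\alpha$ and $k$, and attach a copy of $R_j$ at each of its inputs $x_i$. Call the result $\Psi_{j,\alpha}$, and its inputs $y_i$. They inherit the groups and the weights $w_i$.

Place $\Psi_{j,\alpha}$ in the branch of $o$, and an environment $E_{j'}$ in the opposite branch. There are finitely many triples $(j,\alpha,j')$. Choose $r$ so that, for each of them, $\epsilon_r$ times the number of constants in the two circuits is at most $\epsilon$. Let $A=A(j,\alpha,j')$ consist of the interior vertices of both circuits, together with the vertices of depth less than $r$ in the branches rooted at their constants. Choose $n_0\geq r$ so that Lemma~\ref{lem:slow} holds for $\epsilon$ and all these sets $A$.

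\smallskip
\emph{Step 2: the new source.}
Let $X$ be $n$-good, with associated functions $m_0,\dots,m_K$. Since $\langle m_K-m_0\rangle\leq2$, we can fix $j\in\{1,\dots,K\}$ with
\begin{equation}\label{eq:pigeon}
\langle m_j-m_{j-1}\rangle\leq2/K.
\end{equation}
Fix $\alpha\in\delta\mathbb Z\cap[-1,1]$ within $\delta$ of $\langle m_j\rangle$. Put
\[
\chi(t)=\cos(\omega t+\arg\hat m_j),\qquad\tilde m(t)=\langle m_j\rangle+|\hat m_j|\chi(t).
\]
If $\tau$ has density $(1+\cos\omega s)/T$ on $[0,T]$, then $m_j(t-\tau)$ has mean $\tilde m(t)$. Take independent copies $\tau_i$ of $\tau$. For each group $I$, the sum $Z_I(t)=\sum_{i\in I}w_im_j(t-\tau_i)$ has mean $\tilde m(t)$ and variance at most $\sum_{i\in I} w_i^2\leq1/k$. Treating the groups one at a time, we may therefore fix deterministic delays $\tau_i$ such that
\begin{equation}\label{eq:delays}
\langle|Z_I-\tilde m|\rangle\leq1/\sqrt k\qquad\text{for every group }I.
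\end{equation}

Let $X'$ be the realisation of $\Psi=\Psi_{j,\alpha}$ at level $n$, with a copy of $X$ delayed by $\tau_i$ at each input $y_i$. This is a source of depth $n+1$. Fix any $j'\in\{0,\dots,K\}$, and let $\sigma$ be the process of $[X',E_{j'}]_{n+1}$, with $X'$ rooted at $o$. We must show that $m(t)=\E\sigma_o(t)$ satisfies $|\hat m|\geq\gamma/4$.

\smallskip
\emph{Step 3: the inputs concentrate.}
Let $\mathcal D_i$ be the branch rooted at $x_i$, which contains $y_i$. Since $p(x_i)$ is an interior vertex of $\Psi$, all vertices within distance $n+1$ of it are free. Freeze at $+$ those vertices outside $\mathcal D_i$ that are at distance exactly $n+1$ from $p(x_i)$. The branch opposite to $\mathcal D_i$ then carries $S_n^+$. By the definition of $R_j$, the resulting system around $y_i$ is a copy of $[X,E_j]_n$ delayed by $\tau_i$, in which $p(x_i)$ plays the role of $z_j$. Freezing at $-$ instead gives a delayed copy of $[X,E_{j-1}]_n$.

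Let $\overline\sigma_i(t)$ and $\underline\sigma_i(t)$ be the spins at $y_i$ in these two systems. Then
\[
\underline\sigma_i(t)\leq\sigma_{y_i}(t)\leq\overline\sigma_i(t),\qquad\E\underline\sigma_i(t)=m_{j-1}(t-\tau_i),\qquad\E\overline\sigma_i(t)=m_j(t-\tau_i).
\]
By~\eqref{eq:pigeon}, $\langle\E|\sigma_{y_i}-\overline\sigma_i|\rangle\leq2/K$. Moreover, $S_n^+$ is spherically symmetric, so $\overline\sigma_i(t)$, as a function of the clocks, is invariant under the automorphisms that fix $\mathcal D_i$ pointwise. Lemma~\ref{lem:cov} shows that $\sum_{i\in I}w_i\overline\sigma_i(t)$ has variance at most $1/k+2d^{-(k-1)/2}$. Its mean is $Z_I(t)$. Combining these facts with~\eqref{eq:delays}, we find that $Y_I(t)=\sum_{i\in I}w_i\sigma_{y_i}(t)$ satisfies
\[
\langle\E|Y_I-\tilde m|\rangle\leq\Delta.
\]
Let $\mathcal B_t$ be the event that $|Y_I(t)-\tilde m(t)|>\delta$ for some group $I$. By Markov's inequality and~\eqref{eq:Delta},
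\begin{equation}\label{eq:bad}
\langle\P(\mathcal B_t)\rangle\leq M\Delta/\delta\leq\epsilon/3.
\end{equation}

\smallskip
\emph{Step 4: the root oscillates.}
Let $b\in[-\beta,\beta]$ be the image under $g$ of the output of $E_{j'}$, and put
\[
V(t)=\tanh\big(\Psi((\sigma_{y_i}(t))_i)+b\big).
\]
Let $v$ be the midpoint of the two numbers $\tanh(h^0\pm\rho+b)$. Suppose that $\mathcal B_t$ does not occur. If $\chi(t)\geq\epsilon/3$, then $|\hat m_j|\chi(t)\geq3\delta$ because $X$ is $n$-good. Hence $Y_I(t)\geq\alpha+\delta$ for all $I$, and Lemma~\ref{lem:threshold} gives $V(t)\geq v+\gamma/2$. In the same way, $\chi(t)\leq-\epsilon/3$ gives $V(t)\leq v-\gamma/2$. Since $|V(t)-v|\leq2$ and $\gamma<2$, we have in all cases
\[
\chi(t)(V(t)-v)\geq\tfrac\gamma2|\chi(t)|-\epsilon-3\cdot1_{\mathcal B_t}.
\]
Take expectations and average over $t$, using $\langle\chi\rangle=0$, $\langle|\chi|\rangle=2/\pi$ and~\eqref{eq:bad}. This yields $\langle\chi\,\E V\rangle\geq\gamma/\pi-2\epsilon$.

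By~\eqref{eq:DLR}, $\Gamma_A(\sigma(t))$ is obtained from $V(t)$ by replacing the value of each constant leaf $z$ of $\Psi$ and of $E_{j'}$ by $H_z^r(\sigma(t))$. Lemma~\ref{lem:constants} and the choice of $r$ give $|m^A(t)-\E V(t)|\leq\epsilon$. The system has radius $n_0$, so Lemma~\ref{lem:slow} finally gives
\[
|\hat m|\geq|\hat m^A|-\epsilon\geq\langle\chi\,m^A\rangle-\epsilon\geq\frac\gamma\pi-4\epsilon=\Big(\frac1\pi-\frac1{16}\Big)\gamma>\frac\gamma4.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ising}]
Assume~\eqref{H}, and let $n_0$ be as in Proposition~\ref{prop:step}. Let $X$ be the source in which exactly the vertices of depth at most $n_0$ are free, and whose boundary is $+$ during $[0,T/2)$ and $-$ during $[T/2,T)$. In each half of the period, $[X,E_j]_{n_0}$ is an irreducible finite Markov chain whose rates do not depend on $T$, so it approaches its equilibrium. Consequently, for some $b_j\in[-\beta,\beta]$,
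\[
\lim_{T\to\infty}|\hat m_j|=\frac{\tanh(F^{n_0+1}(\infty)+b_j)-\tanh(F^{n_0+1}(-\infty)+b_j)}\pi\geq\frac\gamma\pi.
\]
We can therefore fix $T\geq n_0$ for which $X$ is $n_0$-good.

By Proposition~\ref{prop:step}, there is an $n$-good source $X_n$ of this same period for every $n\geq n_0$. Rooted at $o$, the systems $[X_n,E_0]_n$ have radius $n$ and satisfy $|\hat m|\geq\gamma/4$. This contradicts Lemma~\ref{lem:noperiodic}. Hence~\eqref{H} is false, and there is a non-reversible stationary measure.
\end{proof}

\end{document}
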